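# The second Lyapunov exponent of random covers of translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Zorich (1997) conjectured that the second Lyapunov exponent of a typical non-hyperelliptic translation surface tends to $1/2$ as the genus grows. We settle this question for random covers. Birkhoff averages on a cover of degree $N$ are ratios of values and weights driven by a stationary sequence of non-negative matrices, so they converge at the rate of a Lyapunov gap, as in the analysis of ratio consensus by B. Gerencsér and L. Gerencsér (2019). We prove that the largest exponent contributed by a uniformly random cover tends to $1/2$ in probability, over a typical surface of any stratum other than that of the once-marked torus. For that stratum, whose covers are the random square-tiled surfaces, we prove the upper bound. The conjecture for entire strata remains open. The square-root estimate behind the result also halves the constant in the inequality of Kojima and McShane between hyperbolic volume and entropy.

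## I. Introduction

### A. The setup and the large genus problem

A translation surface is obtained from a polygon by gluing pairs of sides by translations. The first return map of its vertical flow to a horizontal segment is an interval exchange. For a typical surface $X$ of genus $g$, the ergodic sums of this map are governed by the Kontsevich–Zorich exponents
$$1=\nu_1>\nu_2\ge\dots\ge\nu_g\ge0 .$$
In particular, averages along orbits of length $n$ deviate from their limit by about $n^{\nu_2-1}$, see [28], [14].

On the basis of computer experiments, Kontsevich and Zorich conjectured that, as $g\to\infty$, the exponent $\nu_2$ tends to $1$ for the hyperelliptic components of strata and to $1/2$ for all other components, see [20], [29]. The hyperelliptic case was proved in [10], following [26].

Much less is known about the value $1/2$. Forni [14] proved $\nu_2<1$, with no bound uniform in $g$. The formula of Eskin, Kontsevich and Zorich [11] for the sum of the exponents gives $\nu_2\ge 1/6-o(1)$, but does not determine individual exponents. We know of no model of a random surface of large genus for which the limit $1/2$ has been established.

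### B. Random covers and ratio consensus

Besides sampling from a whole moduli space, a standard way to produce a random surface of large genus is to take a uniformly random cover of a fixed surface. For the spectral gap of hyperbolic surfaces this model was used, for example, in [17]. Here we cover a typical translation surface, allowing branching over its zeros and marked points. For such covers the results quoted above leave the entire range between $1/6$ and $1$.

Our main results, Theorems 9 and 11, state that the largest new exponent of the cover tends to $1/2$. Thus $\nu_2\to1/2$ for random covers of tori with at least two marked points, and of surfaces of genus two. Covers fill only proper invariant submanifolds of their strata, so we do not obtain the original conjecture.

Our setting resembles that of B. Gerencsér and L. Gerencsér [16], who build on [1]. When values and weights are propagated by the same stationary sequence of non-negative matrices, their ratios converge at the rate of a Lyapunov gap. Forward and backward sequential primitivity keep the discrepancies between the weights sub-exponential. We use this device in Lemmas 4 and 6 for Rauzy–Veech induction, where the weights are return times and the ratios are Birkhoff averages.

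Our task is to compute the gap. For the upper bound on the exponent we combine strong convergence of random permutations [4] with rapid decay for mapping class groups [3]. The lower bound is the main difficulty, because cancellation has to be excluded for every vector of values. We show that slow growth forces the sums along forward and backward orbits to agree. These sums converge so fast that their common limit must be constant, and then the vector of values is a coboundary. The passage from this one-block estimate to the exponent is in the spirit of Furstenberg and Kifer [15].

Sections II and III collect the background and the properties of the induction. The results are stated in Sections IV and V, and the main proof occupies Section VI. Section VII is an independent interlude on the volume of mapping tori, and Section VIII concludes. The auxiliary lemmas of Section III are proved in the Appendices.

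## II. Technical preliminaries

We refer to [25] for the facts recalled here. Time is written as a subscript and coordinates as superscripts.

Let $\mathcal A$ be an alphabet of $d\ge2$ letters and let $F$ be the free group on $\mathcal A$. Let $\Delta\subset\mathbb R_+^{\mathcal A}$ be the open unit simplex, with normalized Lebesgue measure $\mathrm{Leb}$. An irreducible pair $\pi$ of orderings of $\mathcal A$, called top and bottom, and a vector $\ell\in\Delta$ define an interval exchange $T$ of $I=[0,1)$. The intervals $I^a$, of lengths $\ell^a$, appear in the top order, and their translates $TI^a$ appear in the bottom order.

The interior endpoints of these two partitions are the *top* and *bottom singularities*. For almost every $\ell$ Keane's condition holds: no forward orbit of a bottom singularity meets a top singularity.

Let $t$ and $b$ be the last letters of the top and bottom orders. A *Rauzy move* removes $I^t\cap TI^b$ from $I$ and passes to the first return map. It has one of two types.

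- If $\ell^t>\ell^b$, every visit to $I^b$ is followed by a visit to $I^t$. The new interval $b$ has return word $bt$.
- If $\ell^b>\ell^t$, every visit to $I^t$ is preceded by a visit to $I^b$. The new interval $t$ has return word $bt$.

All other letters are their own return words. The pairs reachable from $\pi$ form a finite, strongly connected Rauzy class $\mathcal R$. The return words of a sequence $\gamma$ of moves define an automorphism $\theta_\gamma$ of $F$, and $\theta_{\gamma\gamma'}=\theta_\gamma\circ\theta_{\gamma'}$.

A *step* is a maximal run of moves of the same type. Let $Z$ be the map of $\mathcal R\times\Delta$ which performs one step and rescales. For the first $m$ steps, let $r_m$ be the number of moves and $\theta_m$ the automorphism. Let $I_m$ be the induced interval, and $I_m^a$ its subintervals, of lengths $\ell_m^a$ before rescaling.

Let $B_m^{ab}$ count the letters $b$ in $\theta_m(a)$, and put $q_m^a=|\theta_m(a)|$. The *floors* $T^jI_m^a$, $0\le j<q_m^a$, form the tower over $I_m^a$, and the $d$ towers partition $I$. We have
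$$q_m=B_m\mathbf 1,\qquad \ell=B_m^\top\ell_m,\qquad \sum_aq_m^a\ell_m^a=1. \tag{1}$$

**Proposition 1** (Zorich [27]). *The map $Z$ has an ergodic invariant probability measure $\mu$ equivalent to Lebesgue measure. The function $G=\log(d\max_aq_1^a)$ is $\mu$-integrable, and the top Lyapunov exponent $\lambda_1$ of $(B_m)$ is positive. Almost surely, $B_m$ is strictly positive for some $m$.*

Let $\alpha$ be a finitely supported function on a group. For an orthogonal representation $\rho$ we write $\rho(\alpha)=\sum_g\alpha(g)\rho(g)$. We denote by $\|\alpha\|_{\rm reg}$ the norm of this operator in the regular representation.

**Proposition 2** (Bordenave and Collins [4]). *Let the generators of $F$ act by independent uniform permutations of $N$ points, and let $\rho$ be the resulting representation on the vectors of $\mathbb R^N$ with sum zero. Then $\|\rho(\alpha)\|\to\|\alpha\|_{\rm reg}$ in probability as $N\to\infty$, for each finitely supported $\alpha$.*

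**Proposition 3** (Behrstock and Minsky [3]). *The mapping class group of an orientable surface of finite type has the rapid decay property. That is, for any word metric there are $C,s$ such that $\|\alpha\|_{\rm reg}\le Cr^s\|\alpha\|_2$ whenever $\alpha$ is supported in the ball of radius $r\ge1$.*

## III. Sequential primitivity and itineraries

In the terminology of [16], the last claim of Proposition 1 says that the matrices of the steps are sequentially primitive. Let $\psi_m$ be the least $\psi\ge 1$ for which the product of the matrices of steps $m+1,\dots,m+\psi$ is strictly positive.

**Lemma 4.** *Almost surely, for every letter $a$,*
$$q_m^a=e^{\lambda_1m+o(m)},\qquad \ell_m^a=e^{-\lambda_1m+o(m)},\qquad r_m=e^{o(m)},\qquad \psi_m=o(m).$$

**Definition 5.** Fix $\pi$. A measurable set $\mathcal G\subset\Delta$ is *regular* if Keane's condition holds on $\mathcal G$ and the estimates of Lemma 4 are uniform on $\mathcal G$.

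By Egorov's theorem there are regular sets of measure arbitrarily close to $1$. On a regular set each $q_m^a$ is bounded, and the lengths $\ell^a$ are bounded away from $0$.

The next lemma says that the past of the induction cannot confine its future to a small set. It is a form of Kerckhoff's distortion estimate [18].

**Lemma 6.** *For every $\eta>0$ there is $\eta'>0$ with the following property. Let $(\pi,\ell)$ have law $\mu$, and let $\sigma$ be an independent random variable with finitely many values. Let $m\ge0$, and let $E\subset\Delta$ be a set determined by $\pi$, $\sigma$ and the moves of the first $m$ steps, with $\mathrm{Leb}(E)\le\eta'$. Then the length vector of $Z^m(\pi,\ell)$ lies in $E$ with probability at most $\eta$.*

Lemmas 4 and 6 are proved in Appendix I.

For $y\in I$ and $k\in\mathbb Z$, let $a_k$ be the letter with $T^ky\in I^{a_k}$. The forward and backward *itineraries* of $y$ are
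$$w_k(\ell,y)=a_0a_1\cdots a_{k-1},\qquad w_{-k}(\ell,y)=(a_{-k}\cdots a_{-1})^{-1}\qquad(k\ge0).$$
Let $D_n^+$ be the set of points $T^{-i}\beta$ with $0\le i<n$ and $\beta$ a top singularity. Let $D_n^-$ be the set of points $T^i\beta'$ with $0\le i<n$ and $\beta'$ a bottom singularity. Then $w_{\pm n}(\ell,\cdot)$ is constant on each component of $I\setminus D_n^\pm$. Keane's condition gives $D_n^+\cap D_n^-=\emptyset$.

**Lemma 7.** *Let $\mathcal G$ be regular and let $\varepsilon>0$. There are $C,c>0$ such that:*

*(i) For all $k\ne0$ and $u\in F$, the set $\{(\ell,y)\in\mathcal G\times I:\ w_k(\ell,y)=u\}$ has measure at most $C|k|^{-d-1+\varepsilon}$.*

*(ii) For all $\ell\in\mathcal G$ and $n\ge1$, distinct points of $D_n^+\cup D_n^-\cup\{0,1\}$ are at least $cn^{-1-\varepsilon}$ apart.*

The proof is in Appendix II.

Itineraries are long words in $F$, but they are short in a mapping class group containing $F$. This leads to the following estimate, proved in Appendix III. For fixed $\pi$, let $\mathcal W_r$ consist of the factors of the words $\theta_\gamma(a)\theta_\gamma(b)$ and their inverses. Here $a,b\in\mathcal A$, and $\gamma$ is any sequence of at most $r$ moves from $\pi$.

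**Lemma 8.** *There are $C,s$, depending only on $\mathcal R$, such that $\|\alpha\|_{\rm reg}\le Cr^s\|\alpha\|_2$ for all $r\ge1$ and all $\alpha$ supported in $\mathcal W_r$.*

## IV. Ratio consensus on a random cover

Let $\sigma=(\sigma_a)_{a\in\mathcal A}$ be independent uniform permutations of $\{1,\dots,N\}$, independent of $(\pi,\ell)\sim\mu$. They define a right action of $F$, and the extension
$$T_\sigma(y,i)=(Ty,\ i\cdot a),\qquad y\in I^a .$$
Put $(\rho(g)v)^i=v^{i\cdot g}$ for $v\in\mathbb R^N$.

A vector of values $x=(x(a))_{a\in\mathcal A}\in(\mathbb R^N)^{\mathcal A}$ is a function which is constant on each of the $dN$ intervals of $T_\sigma$. It extends uniquely to $F$ by the rule
$$x(gh)=x(g)+\rho(g)x(h). \tag{2}$$
Then $x(w_k(\ell,y))$ is the vector of Birkhoff sums of length $k$ starting from the $N$ points above $y$. Define
$$M_mx=\big(x(\theta_m(a))\big)_{a\in\mathcal A},\qquad \rho_m=\rho\circ\theta_m .$$
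The extension of $M_mx$ with respect to $\rho_m$ is $x\circ\theta_m$.

Composition with an automorphism preserves the uniform distribution on the actions of $F$. Hence $\rho_m$ has the law of $\rho$ and is independent of $(\pi,\ell)$. Consequently $M_m=A_m\cdots A_1$ for a stationary sequence $(A_m)$ of non-negative invertible matrices.

A single step has the form $a\mapsto at^{k_a}$ with $t$ fixed, or $a\mapsto b^{k_a}a$ with $b$ fixed. So $|\theta_1^{-1}(a)|=|\theta_1(a)|$, and (2) gives
$$\log\|A_m^{\pm1}\|\le G\circ Z^{m-1}. \tag{3}$$

For the initial weights $\mathbf 1$ we have $(M_m\mathbf 1)^{a,i}=q_m^a$. The ratios $(M_mx)^{a,i}/(M_m\mathbf 1)^{a,i}$ are therefore the averages of $x$ along the towers of $T_\sigma$.

On vectors which do not depend on the sheet $i$, the matrix $M_m$ acts as $B_m$. An invariant complement is $V^{\mathcal A}$, where $V\subset\mathbb R^N$ is the space of vectors with sum zero. The largest *new exponent* is
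$$\lambda_N^{\rm new}=\lim_{m\to\infty}\frac1m\log\big\|M_m|_{V^{\mathcal A}}\big\| .$$
By Kingman's theorem this limit exists almost surely and in $L^1$. It may be random, since $(A_m)$ need not be ergodic.

**Theorem 9.** *For every Rauzy class on $d\ge2$ letters,*
$$\lim_{N\to\infty}\mathbb E\,\big(\lambda_N^{\rm new}-\lambda_1/2\big)^+=0. \tag{4}$$
*If $d\ge3$, then*
$$\lim_{N\to\infty}\mathbb E\,\big|\lambda_N^{\rm new}-\lambda_1/2\big|=0. \tag{5}$$

In the language of ratio consensus this reads as follows.

**Corollary 10.** *Let $d\ge3$. For Lebesgue-almost every $x\in V^{\mathcal A}$, almost surely,*
$$\lim_{m\to\infty}\frac1m\log\max_{a,i}\left|\frac{(M_mx)^{a,i}}{(M_m\mathbf 1)^{a,i}}\right|=-(\lambda_1-\lambda_N^{\rm new}).$$
*The gap $\lambda_1-\lambda_N^{\rm new}$ tends to $\lambda_1/2$ in probability.*

*Proof of Corollary 10.* By the theorems of Oseledec and Fubini, $\|M_mx\|$ has exponent $\lambda_N^{\rm new}$ for almost every $x$. Every denominator has exponent $\lambda_1$ by Lemma 4. Now apply Theorem 9. ∎

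## V. Specification for translation surfaces

Fix a connected component of a stratum of translation surfaces of genus $g$, with marked points allowed. Let $X$ be sampled from its Masur–Veech measure, and let $\Sigma\ne\emptyset$ be the set of zeros and marked points. The group $\pi_1(X\setminus\Sigma)$ is free of rank $d=2g+|\Sigma|-1$.

A uniformly random action $\sigma$ of this group on $N$ points defines a cover $X_\sigma\to X$, branched only over $\Sigma$. With probability tending to one the cover is connected, and the monodromy around each point of $\Sigma$ has $o(N)$ cycles [23]. Its genus is then $(d-1)N/2+o(N)$. We set $\nu_2(X)=0$ when $X$ is a torus.

**Theorem 11.** *If $(g,|\Sigma|)\ne(1,1)$, then*
$$\nu_2(X_\sigma)\to\max\{1/2,\ \nu_2(X)\}\quad\text{in probability as }N\to\infty .$$
*If $(g,|\Sigma|)=(1,1)$, then $P(\nu_2(X_\sigma)>1/2+\varepsilon)\to0$ for every $\varepsilon>0$.*

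In genus two $\nu_2(X)$ equals $1/3$ or $1/2$, see [2]. So the limit is $1/2$ over surfaces of genus two, as it is over tori with at least two marked points. The second claim concerns a uniformly random surface tiled by $N$ squares, in a typical direction.

*Proof of Theorem 11.* Almost every $X$ is a suspension of an interval exchange from a fixed Rauzy class on $d$ letters. The group $\pi_1(X\setminus\Sigma)$ is identified with $F$ as in Appendix III, and $X_\sigma$ is a suspension of $T_\sigma$.

Call the vectors $(u-\rho(a)u)_a$ coboundaries. The quotient of $(\mathbb R^N)^{\mathcal A}$ by the coboundaries is $H^1(X_\sigma\setminus\Sigma_\sigma;\mathbb R)$, where $\Sigma_\sigma$ is the preimage of $\Sigma$. On this quotient $M_m$ is the Kontsevich–Zorich cocycle, sampled at the Teichmüller times $-\log|I_m|=\lambda_1m+o(m)$, as in [27].

The cocycle is bounded on the coboundaries. On the quotient of $H^1(X_\sigma\setminus\Sigma_\sigma)$ by $H^1(X_\sigma)$ it acts by permuting the punctures. Neither part contributes a positive exponent. Hence $\nu_2(X_\sigma)=\max\{\nu_2(X),\lambda_N^{\rm new}/\lambda_1\}$ for connected covers, and Theorem 9 applies. ∎

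## VI. Proof of Theorem 9

From now on $M_m$ is restricted to $V^{\mathcal A}$. The estimates below are deterministic in $\rho$, and use only the following property.

**Condition 12.** An orthogonal representation $\rho$ of $F$ on a finite-dimensional space $V$ is *$L$-tempered* if $\|\rho(\alpha)\|\le2\|\alpha\|_{\rm reg}$ for all $\alpha$ supported on words of length at most $L$.

These $\alpha$ form a finite-dimensional space, and $\|\rho(\alpha)\|\le\|\alpha\|_1$. Applying Proposition 2 to a finite net, we see that for each fixed $L$ our random $\rho$ is $L$-tempered with probability tending to one.

Automorphisms preserve $\|\cdot\|_{\rm reg}$. Hence $\rho\circ\theta$ is $L$-tempered whenever $\rho$ is $(L\max_a|\theta(a)|)$-tempered.

**Lemma 13.** *Let $\rho$ be $L$-tempered. For $\xi,v\in V$,*
$$\sum_{u\in\mathcal W_r,\ |u|\le L}\langle\rho(u)\xi,v\rangle^2\le Cr^{2s}\|\xi\|^2\|v\|^2 . \tag{6}$$
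*If $\gamma$ has at most $r$ moves and $q=\max_a|\theta_\gamma(a)|\le L$, then for $x\in V^{\mathcal A}$,*
$$\big\|(x(\theta_\gamma(a)))_a\big\|\le Cr^s\sqrt q\,\|x\|. \tag{7}$$

*Proof of Lemma 13.* Put $\alpha(u)=\langle\rho(u)\xi,v\rangle$ on the index set of (6). By Lemma 8,
$$\|\alpha\|_2^2=\langle\rho(\alpha)\xi,v\rangle\le2Cr^s\|\alpha\|_2\|\xi\|\|v\|,$$
which gives (6).

By (2) we have $x(\theta_\gamma(a))=\sum_b\rho(\alpha_{ab})x(b)$, where $\alpha_{ab}$ is the indicator of the prefixes of $\theta_\gamma(a)$ that are followed by $b$. Since $\|\alpha_{ab}\|_2\le\sqrt q$, Lemma 8 gives (7). ∎

*Proof of (4).* By Kingman's theorem, $\lambda_N^{\rm new}$ is at most the conditional expectation of $m^{-1}\log\|M_m\|$ given the invariant $\sigma$-algebra. Therefore, for every $m$,
$$\mathbb E\,(\lambda_N^{\rm new}-\lambda_1/2)^+\le\mathbb E\,\big(m^{-1}\log\|M_m\|-\lambda_1/2\big)^+ .$$

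Let $\delta,\eta>0$. Choose a regular set for each $\pi$, so that together they have $\mu$-measure at least $1-\eta$. By (7) and Lemma 4 we can fix $m$ and $L$ so that the last integrand is at most $\delta$ whenever $\ell$ lies in these sets and $\rho$ is $L$-tempered.

For large $N$ the complementary event has probability at most $2\eta$. By (3) the integrand is always at most
$$\bar G_m=\frac1m\sum_{j<m}G\circ Z^j .$$
The family $(\bar G_m)$ is uniformly integrable. Since $\delta$ and $\eta$ are arbitrary, (4) follows. ∎

For the rest of the section let $d\ge3$. Given $x\in V^{\mathcal A}$ and $v\in V$, define
$$\varphi_k^v(\ell,y)=\langle x(w_k(\ell,y)),v\rangle,\qquad R_n^v=\max_{n\le k\le L}|\varphi_k^v-\varphi_n^v|+\max_{n\le k\le L}|\varphi_{-k}^v-\varphi_{-n}^v| .$$
The Birkhoff sums may grow in norm, but their component in a fixed direction stabilizes quickly.

**Lemma 14.** *Let $\mathcal G$ be regular, let $\rho$ be $L$-tempered, and let $\|x\|,\|v\|\le1$. For $1\le n\le L$,*
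$$\|R_n^v\|_{L^2(\mathcal G\times I)}\le Cn^{-5/4},$$
*where $C$ depends only on $\mathcal R$ and $\mathcal G$.*

*Proof of Lemma 14.* For all $k\in\mathbb Z$ we have
$$\varphi_{k+1}^v-\varphi_k^v=\langle\rho(w_k)x(a_k),v\rangle .$$
Choose $m=O(\log(2n))$ such that $\min_aq_m^a\ge2n$ on $\mathcal G$. An orbit segment of length at most $2n$ meets at most two consecutive passages through the towers of step $m$. Hence $w_k\in\mathcal W_r$ for $|k|\le2n$ and $\ell\in\mathcal G$, with $r^{2s}\le Cn^{1/4}$.

Split the integral below according to the value of $w_k$, noting that different $k$ give different words. Lemma 7(i) with $\varepsilon=1/4$, followed by (6), yields
$$\int_{\mathcal G\times I}\ \sum_{n\le k<\min(2n,L)}|\varphi_{k+1}^v-\varphi_k^v|^2\le Cn^{-d-3/4}\sum_a\sum_{u\in\mathcal W_r,\,|u|\le L}\langle\rho(u)x(a),v\rangle^2\le Cn^{-d-1/2}.$$
By the Cauchy–Schwarz inequality, the sum of the absolute values of these increments has $L^2$ norm at most $Cn^{-d/2+1/4}\le Cn^{-5/4}$.

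The same argument applies to negative $k$. Summing over the dyadic blocks starting at $n,2n,4n,\dots$ proves the lemma. ∎

It is essential that the exponent $5/4$ exceeds $1$. Write $\partial_\rho u=(u-\rho(a)u)_a$ for the coboundary of $u\in V$, and put
$$|x|_\rho=\min_{u\in V}\|x-\partial_\rho u\| .$$
Note that $M_m\partial_\rho u=\partial_{\rho_m}u$.

**Lemma 15.** *Fix $\pi$ and $\delta,\eta>0$. For every sufficiently large $m$ there is $L$ such that, if $\rho$ is $L$-tempered and $\|x\|=|x|_\rho=1$, then*
$$\mathrm{Leb}\{\ell:\ \|M_mx\|\le e^{(\lambda_1/2-\delta)m}\}\le\eta .$$

*Proof of Lemma 15.* Fix a regular set $\mathcal G$ of measure at least $1-\eta/2$. We shall choose first $n$, then $m$, and then $L$ larger than $n$ and than all $q_m^a$ on $\mathcal G$. The constants and error terms below do not depend on $\rho$, $x$, $v$ or $L$.

Suppose the conclusion fails. Then $\|M_mx\|\le e^{(\lambda_1/2-\delta)m}$ on a set $E\subset\mathcal G$ with $\mathrm{Leb}(E)\ge\eta/2$. Let $v$ be any unit vector.

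*Step 1: forward and backward sums nearly agree.* Let $\ell\in E$ and $y\in T^jI_m^a$, where $0\le j<q_m^a$. Let $p_j$ be the prefix of $\theta_m(a)$ of length $j$. Then $w_{-j}=p_j^{-1}$ and $w_{q_m^a-j}=p_j^{-1}\theta_m(a)$. By (2),
$$\varphi^v_{q_m^a-j}-\varphi^v_{-j}=\big\langle\rho(p_j^{-1})\,x(\theta_m(a)),\,v\big\rangle .$$
Regard this as a function of $y\in I$. By (6), the integral of its square is at most
$$Cr_m^{2s}\,\max_a\ell_m^a\,\|M_mx\|^2\le e^{-2\delta m+o(m)} .$$

If $j\ge n$ and $q_m^a-j\ge n$, this function differs from $\varphi_n^v-\varphi_{-n}^v$ by at most $R_n^v$. The remaining points $y$ have measure at most $2n|I_m|$, and $|\varphi_n^v-\varphi_{-n}^v|\le2n$ everywhere. Lemma 14 now gives
$$\int_{E\times I}|\varphi_n^v-\varphi_{-n}^v|\le Cn^{-5/4}+e^{-\delta m+o(m)}+4n^2e^{-\lambda_1m+o(m)}\le C'n^{-5/4}, \tag{8}$$
provided that $m$ is large in terms of $n$.

*Step 2: the forward sums are nearly constant in $y$.* Suppose $\varphi_n^v(\ell,\cdot)$ has a jump of size $J$ at a point $p\in D_n^+$. By Lemma 7(ii), the interval of length $\kappa=cn^{-9/8}$ centered at $p$ lies in $I$ and contains no other point of $D_n^+\cup D_n^-$. So $\varphi_{-n}^v$ is constant on this interval, and the integral of $|\varphi_n^v-\varphi_{-n}^v|$ over it is at least $|J|\kappa/2$.

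The intervals belonging to different $p$ are disjoint. Thus the oscillation of $\varphi_n^v$ in $y$ is at most $2\kappa^{-1}\int_I|\varphi_n^v-\varphi_{-n}^v|\,dy$. By (8),
$$\frac1{\mathrm{Leb}(E)}\int_E\operatorname*{osc}_{y\in I}\varphi_n^v\,d\ell\le Cn^{-1/8}. \tag{9}$$

*Step 3: $x$ is nearly a coboundary.* Let $u\in V$ be the average of $x(w_n)$ over $E\times I$. It does not depend on $v$. Fix a letter $a$ and put $v'=\rho(a)^{-1}v$. For $y\in I^a$, rule (2) gives
$$\varphi_{n+1}^v(\ell,y)=\langle x(a),v\rangle+\varphi_n^{v'}(\ell,Ty).$$
Average this identity first over $y\in I^a$ and then over $\ell\in E$.

Since $\ell^a$ is bounded below on $\mathcal G$, Lemma 14 allows us to replace $\varphi_{n+1}^v$ by $\varphi_n^v$ at a cost of $Cn^{-5/4}$. By (9), the average of the left side is then within $Cn^{-1/8}$ of $\langle u,v\rangle$. By (9) applied to $v'$, the average of the last term is within $Cn^{-1/8}$ of $\langle u,v'\rangle=\langle\rho(a)u,v\rangle$.

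As $v$ and $a$ were arbitrary, $\|x-\partial_\rho u\|\le Cn^{-1/8}$. For large $n$ this contradicts $|x|_\rho=1$. ∎

To iterate this estimate we need growth modulo coboundaries.

**Lemma 16.** *Let $\delta,\eta>0$. For every sufficiently large $m$ there is $L$ such that, for all $\pi\in\mathcal R$, all $L$-tempered $\rho$ and all $x$,*
$$\mathrm{Leb}\{\ell:\ |M_mx|_{\rho_m}<e^{(\lambda_1/2-\delta)m}|x|_\rho\}\le\eta .$$

*Proof of Lemma 16.* Since $\mathcal R$ is finite we may fix $\pi$, and we may assume $\delta<\lambda_1/2$. Subtracting a coboundary from $x$ and rescaling, we may also assume $\|x\|=|x|_\rho=1$.

Apply Lemma 15 at time $2m$. Outside a set of measure $\eta$, the vector $\ell$ lies in a fixed regular set and
$$\|M_{2m}x\|\ge e^{(\lambda_1-\delta/2)m}. \tag{10}$$

For such $\ell$ take the orthogonal decomposition $M_mx=z+\partial_{\rho_m}u$, so that $\|z\|=|M_mx|_{\rho_m}$. By (7), $\|\partial_{\rho_m}u\|\le e^{\lambda_1m/2+o(m)}$.

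Let $Q=\frac1{2d}\sum_a(a+a^{-1})$. Kesten's formula gives $\|Q\|_{\rm reg}=\sqrt{2d-1}/d\le\sqrt3/2$. For large $L$ it follows that $\|\rho_m(Q^{10})\|\le1/2$. Hence
$$\|u\|\le2\|u-\rho_m(Q^{10})u\|\le20\|\partial_{\rho_m}u\| .$$

The steps from $m$ to $2m$ comprise $e^{o(m)}$ moves. Their return words have length at most $\max_aq_{2m}^a/\min_aq_m^a=e^{\lambda_1m+o(m)}$. Enlarging $L$, we may apply (7) to $\rho_m$ and obtain
$$\|M_{2m}x\|\le\|M_{2m}M_m^{-1}z\|+\|\partial_{\rho_{2m}}u\|\le e^{\lambda_1m/2+o(m)}(\|z\|+1).$$
Comparison with (10) gives $\|z\|\ge e^{(\lambda_1/2-\delta)m}$ for large $m$. ∎

*Proof of (5).* Fix $0<\delta<\lambda_1/2$. By uniform integrability, choose $\eta>0$ such that for every $m$ the integral of $\lambda_1/2+\bar G_m$ over any event of probability at most $2\eta$ is at most $\delta$. Take $\eta'$ from Lemma 6. Then take $m$ and $L$ from Lemma 16, applied with $\delta$ and $\eta'$. Finally let $N\ge2$ be so large that $\rho$ is $L$-tempered with probability at least $1-\eta$.

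The coboundaries form a proper subspace of $V^{\mathcal A}$. Choose $x$ outside it, as a function of $\sigma$, and put
$$Y_j=\log|M_{(j+1)m}x|_{\rho_{(j+1)m}}-\log|M_{jm}x|_{\rho_{jm}} .$$

The pair $(\rho_{jm},M_{jm}x)$ is determined by $\pi$, $\sigma$ and the moves of the first $jm$ steps. The representation $\rho_{jm}$ has the law of $\rho$, so it is $L$-tempered with probability at least $1-\eta$. When it is, Lemma 16 shows that $Y_j<(\lambda_1/2-\delta)m$ only if the current length vector falls in a set of measure at most $\eta'$ determined by these data. By Lemma 6,
$$P\big(Y_j<(\lambda_1/2-\delta)m\big)\le2\eta\qquad\text{for all }j .$$

By (3) we always have $Y_j\ge-m\,\bar G_m\circ Z^{jm}$. The choice of $\eta$ therefore gives $\mathbb EY_j\ge(\lambda_1/2-2\delta)m$. Since $\sum_{j<J}Y_j\le\log\|M_{Jm}\|$, we conclude that
$$\mathbb E\lambda_N^{\rm new}\ge\lambda_1/2-2\delta$$
for all large $N$. Together with (4), this proves (5). ∎

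## VII. An interlude on entropy and volume

The value $1/2$ comes from the fact that the $q$ prefixes of a word are orthogonal in $\ell^2(F)$. The same fact is useful for a single pseudo-Anosov map.

Let $f$ be a pseudo-Anosov map of an orientable surface $S$ of finite type, with stretch factor $\Lambda$ and mapping torus $S_f$. Kojima and McShane [19], see also Brock and Bromberg [5], proved
$$\mathrm{Vol}(S_f)\le3\pi|\chi(S)|\log\Lambda .$$
Estimates of $L^2$-torsion in terms of entropy appear in [9] and [7]. We follow that route, but measure the Fox derivatives in the $\ell^2$ norm.

**Theorem 17.** *For every orientation-preserving pseudo-Anosov map $f$ of $S$,*
$$\mathrm{Vol}(S_f)\le\frac{3\pi}2\,|\chi(S)|\log\Lambda .$$

*Proof of Theorem 17.* First let $S$ have punctures, so that $\pi_1(S)=F$ has rank $d=|\chi(S)|+1$. Let $\theta$ be an automorphism induced by $f$. Then $|\theta^{\pm n}(a)|\le\Lambda^{n+o(n)}$ for every generator $a$, see [13, Exposé 10].

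Write $\Gamma=\pi_1(S_f)=\langle F,z\mid zgz^{-1}=\theta(g)\rangle$. Let $J(\theta)$ be the matrix of Fox derivatives $\partial\theta(a)/\partial b$, and let $A=z^{-1}J(\theta)$ act on $\ell^2(\Gamma)^d$. By the chain rule, $A^n=z^{-n}J(\theta^n)$ for all $n\in\mathbb Z$.

The $L^2$-torsion of $\Gamma$ equals $-\log\det(1-A)$, where $\det$ is the Fuglede–Kadison determinant, see [21, Section 7.4] and [7]. By the theorem of Lück and Schick [22] it also equals $-\mathrm{Vol}(S_f)/6\pi$.

Let $\omega$ be the Brown measure [6] of $A$, of total mass $d$. It satisfies $\log\det(c-A)=\int\log|c-\zeta|\,d\omega(\zeta)$ for all $c\in\mathbb C$. It is rotation invariant, because multiplying $z$ by a complex number of modulus one defines a trace-preserving automorphism. Averaging over $|c|=1$, we get
$$\frac{\mathrm{Vol}(S_f)}{6\pi}=\int\log^+|\zeta|\,d\omega(\zeta). \tag{11}$$

A reduced word traverses distinct edges of the Cayley tree. Hence Brown's version of Weyl's inequality [6] gives
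$$\int|\zeta|^{2n}\,d\omega\le\operatorname{tr}_\Gamma\big((A^n)^*A^n\big)=\sum_a|\theta^n(a)|,\qquad n\in\mathbb Z .$$
Letting $n\to\pm\infty$, we see that $\omega$ is supported in the annulus $\Lambda^{-1/2}\le|\zeta|\le\Lambda^{1/2}$.

The automorphism $\theta$ is a product of elementary Nielsen transformations, whose Fox matrices have determinant one. So $\int\log|\zeta|\,d\omega=0$, and the right side of (11) equals
$$\frac12\int\big|\log|\zeta|\big|\,d\omega\le\frac d4\log\Lambda .$$
This proves the theorem for punctured $S$, with $|\chi(S)|+1$ in place of $|\chi(S)|$.

For general $S$, take a connected cover of degree $k$ to which some power $f^j$ lifts. If $S$ is closed, choose $j$ so that the lift has a fixed point, and remove that point. Drilling out its orbit does not decrease the volume [24, Chapter 6]. In either case
$$kj\,\mathrm{Vol}(S_f)\le\frac{3\pi}2\,(k|\chi(S)|+2)\,j\log\Lambda .$$
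Divide by $kj$ and let $k\to\infty$. ∎

## VIII. Discussion and conclusion

The proof of Theorem 9 uses only two properties of the random representation: its law is invariant under automorphisms of $F$, and it converges strongly to the regular representation. Independent Haar orthogonal matrices have both properties [8]. So the theorem also holds for the cocycle twisted by a random orthogonal local system of large rank.

*Remaining questions.* The assumption $d\ge3$ enters only through Lemma 14. For $d=2$ the same computation gives $n^{-1+\varepsilon}$, which just fails to outweigh the separation bound in Lemma 7(ii). The lower bound for random square-tiled surfaces therefore remains open. For entire strata the alphabet itself grows, and one would need a substitute for Proposition 2 together with estimates uniform in $d$.

*Conclusion.* We have found the limit of the Lyapunov gap on random covers. The largest new Kontsevich–Zorich exponent tends to the value $1/2$ predicted for typical surfaces of large genus. The underlying square-root estimate also improves the volume–entropy inequality by a factor of two.

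## Appendix I. Sequential primitivity

*Proof of Lemma 4.* For some $j$ the event $B_j>0$ has positive probability. By the ergodic theorem, strictly positive blocks of $j$ steps occur with positive limiting frequency. Hence $\psi_m=o(m)$. For the same reason there is $m'=m-o(m)$ such that the block of steps from $m'$ to $m$ is strictly positive.

We have $\max_aq_m^a=e^{\lambda_1m+o(m)}$ and $\min_aq_m^a\ge\max_aq_{m'}^a$, which proves the claim on the weights. By (1),
$$\frac1{\max_bq^b_{m+\psi_m}}\le|I_{m+\psi_m}|\le\ell_m^a\le\frac1{q_m^a}, \tag{12}$$
which proves the claim on the lengths.

Finally, step $m$ has at most $\exp(G\circ Z^{m-1})$ moves, and $G\circ Z^m=o(m)$ because $G$ is integrable. ∎

*Proof of Lemma 6.* Call the time $m$ *$K$-balanced* if $\max_aq_m^a\le K\min_aq_m^a$. For $m\ge j$ this holds whenever the product of the last $j$ matrices has all entries in $[1,K]$. For $m<j$ it holds whenever $\max_aq_j^a\le K$. By stationarity we can choose $j$, and then $K$, so that each $m$ is $K$-balanced with probability at least $1-\eta/2$.

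Now sample $(\pi,\ell)$ from normalized Lebesgue measure, and condition on $\pi$, $\sigma$ and the moves of the first $m$ steps. The new length vector $\ell'$ ranges over the half of $\Delta$ on which the next move has the opposite type, or over all of $\Delta$ if $m=0$. Its density is proportional to the Jacobian $(q_m\cdot\ell')^{-d}$. At a $K$-balanced time this density is at most $2K^d$.

So the event that $m$ is $K$-balanced and $\ell'\in E$ has Lebesgue probability at most $2K^d\eta'$. Since $\mu$ is absolutely continuous, its probability under $\mu$ is at most $\eta/2$ for small $\eta'$. This choice does not depend on $m$ or $\sigma$. ∎

## Appendix II. The geometry of itineraries

*Proof of Lemma 7(i).* Since $w_{-k}(\ell,y)=w_k(\ell,T^{-k}y)^{-1}$ and $T$ preserves length, it is enough to treat large positive $k$. Fix a small $\varepsilon'>0$ and put $m=\lfloor(1-\varepsilon')\lambda_1^{-1}\log k\rfloor$.

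Fix $(\ell,y)$ in the set under consideration. For this $\ell$ put
$$r=r_m,\qquad H=\max_aq_m^a,\qquad H'=\max_aq^a_{m+\psi_m}.$$
Uniformly on $\mathcal G$ we have $rH+H'=o(k)$. Consider the time windows $W_j=[jH,k-jH)$, $0\le j\le r$. During $W_r$ the orbit of $y$ passes completely through a tower of step $m+\psi_m$. It therefore visits every subinterval of the exchange induced by $j$ moves, for each $j\le r$.

Let $(\ell',y')$ be another point of the set. We prove the following by induction on $j\le r$: the first $j$ moves of $\ell$ and $\ell'$ agree, and during $W_j$ the two orbits visit their $j$-th induced intervals at the same times and with the same letters. For $j=0$ this is the equality of the itineraries.

Assume the claim for some $j<r$, and let $t,b$ be the current last letters. For a visit during $W_{j+1}$, the preceding and following visits lie in $W_j$. Under either type of move, the visits that are deleted are exactly those with letter $t$ preceded by letter $b$. So the new visiting times agree during $W_{j+1}$.

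If the move of $\ell$ is of the first type, its orbit visits the new interval $t$ during $W_{j+1}$. This gives a letter $t$ not preceded by $b$, which excludes the second type for $\ell'$. If the move of $\ell$ is of the second type, its orbit visits the new interval $b$. This gives a letter $b$ not followed by $t$, which excludes the first type for $\ell'$. Thus the types agree. The new letter of a visit is determined by the type, its old letter and the next old letter, and this completes the induction.

It follows that $\ell'$ lies in the simplex of vectors whose first $r$ moves are those of $\ell$. Since $\det B_m=1$, this simplex has measure $\prod_a(q_m^a)^{-1}$. Moreover, the orbit of $y'$ visits the $r$-th induced interval of $\ell'$ at a prescribed time. By (1) that interval has length at most $1/\min_aq_m^a$. The measure of our set is thus at most
$$(\min_aq_m^a)^{-d-1}=k^{-(d+1)(1-\varepsilon')+o(1)} .$$
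Taking $\varepsilon'$ small proves (i). ∎

*Proof of Lemma 7(ii).* A move cuts the interval at the rightmost singularity. If this is a top singularity, it is replaced by its preimage under the current exchange. If it is a bottom singularity, it is replaced by its image. The other singularities are unchanged.

By induction, the top singularities on $I_m$ are the first entries into $I_m$ of the backward orbits of the original top singularities. Likewise, the bottom singularities on $I_m$ are the first entries of the forward orbits of the original bottom singularities. Consequently, before entering $I_m$, all these orbits run through left endpoints of floors of step $m$.

Let $m'$ be the least time with $\min_aq_{m'}^a\ge n$, and put $m=m'+\psi_{m'}$. Every singularity on $I_{m'}$ lies at distance at least $\min_a\ell_{m'}^a$ from $0$. By (12) it lies outside $I_m$. Each of our orbits must therefore make a further return to $I_{m'}$ before it enters $I_m$, and this takes at least $n$ iterations.

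Hence $D_n^+\cup D_n^-$ consists of endpoints of floors of step $m$. Distinct endpoints are at least $\min_a\ell_m^a=n^{-1+o(1)}$ apart, uniformly on $\mathcal G$. ∎

## Appendix III. Rapid decay for itineraries

*Proof of Lemma 8.* Let $S$ be a suspension surface of an exchange with combinatorics $\pi$, with its zeros and marked points removed. Take a base point on $I$ near $0$. For each letter $a$ consider the loop which runs along $I$ to $I^a$, follows the vertical flow until it returns to $I$, and closes up along $I$. These loops freely generate $\pi_1(S)$, which we identify with $F$.

After a sequence $\gamma$ of moves, the same surface is a suspension of the induced exchange, and the new loops are the words $\theta_\gamma(a)$. Two suspensions with the same combinatorics are related by a homeomorphism matching their loops. So if $\gamma$ returns to $\pi$, then $\theta_\gamma$ belongs to the group $\mathcal M$ of mapping classes of $S$ fixing the base point.

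The group $\mathcal M$ acts faithfully on $F$. By the Birman exact sequence it contains $F$, acting by inner automorphisms [12]. It has finite index in the mapping class group of $S$ with the base point removed, so it has rapid decay by Proposition 3. Let $|\cdot|_{\mathcal M}$ be a word length on it.

For each element of $\mathcal R$ fix a sequence of moves leading back to $\pi$. Let $\gamma_j$ consist of the first $j$ moves of $\gamma$, and let $\tau_j$ be the fixed return sequence from its endpoint. Put $g_j=\theta_{\gamma_j}\circ\theta_{\tau_j}\in\mathcal M$. The elements $g_{j-1}^{-1}g_j$ belong to a fixed finite set, so $|g_j|_{\mathcal M}\le C(j+1)$.

Inside $\mathcal M$ we have
$$\theta_{\gamma_j}(a)=g_j\,\theta_{\tau_j}^{-1}(a)\,g_j^{-1},$$
and the middle factor belongs to a fixed finite set. Hence $|\theta_{\gamma_j}(a)|_{\mathcal M}\le C(j+1)$.

Each word $\theta_{\gamma_j}(a)$ is a concatenation of at most two words $\theta_{\gamma_{j-1}}(b)$. By induction, any prefix of it is a product of at most $j+1$ words $\theta_{\gamma_i}(b)$ with $i\le j$. A factor is a quotient of two prefixes. Therefore $\mathcal W_r$ lies in a ball of radius $Cr^2$ in $\mathcal M$.

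The restriction to $F$ of the regular representation of $\mathcal M$ is a multiple of the regular representation of $F$. So $\|\alpha\|_{\rm reg}$ may be computed in $\mathcal M$, and rapid decay proves the lemma. ∎
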